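\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\un}{\underline}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dW}{d_{\mathrm W}}
\newcommand{\K}{\mathcal K}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\numberwithin{equation}{section}

\title[Stochastic stability without domination]{Stochastic stability of
non-uniformly\\ hyperbolic attractors without domination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37D25. Secondary: 37C40, 37E05, 37H30.}
\keywords{Stochastic stability, SRB measure, non-uniform hyperbolicity,
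Remez inequality, topological Collet--Eckmann condition}

\begin{document}

\begin{abstract}
We give a criterion for the stochastic stability of $C^\infty$ attractors with
one expanding direction. It involves the unperturbed map only, and asks for
neither a dominated splitting nor strong dissipation, so tangencies and
critical points are allowed. For surface diffeomorphisms that do not expand
area, we deduce that an SRB measure with exponential tails is stochastically
stable if volume converges to it exponentially fast and the unstable
separatrices of all saddles cross its stable lamination. For topologically
exact interval maps with non-flat critical points and no neutral cycles, we
deduce that exponential mixing implies stochastic stability, with a H\"older
rate. The main step is a Remez-type principle: small noise cannot conceal the
instability of deterministic orbits.
\end{abstract}

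\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The statistics of a chaotic system are of physical interest only if they
survive a small amount of noise. This requirement is called \emph{stochastic
stability}, and it is part of Palis's program \cite{Pa} for typical attractors.
It holds for uniformly hyperbolic attractors, by work of Kifer \cite{Ki} and
Young \cite{Y86}. One would like to know whether non-uniform hyperbolicity, in a
sufficiently quantitative form, implies it as well.

Two kinds of partial answer are available. Results of the first kind apply to
broad classes of maps, but make an assumption on the \emph{perturbed} system.
Alves, Ara\'ujo and V\'asquez \cite{AAV} consider non-uniformly hyperbolic
diffeomorphisms with a dominated splitting, and show that stochastic stability
is equivalent to non-uniform expansion along random orbits. The papers
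\cite{AA,AV} treat non-uniformly expanding maps in the same spirit; see also
\cite{CY} for an approach through entropy. Results of the second kind assume
nothing about random orbits, but depend on a detailed description of the
critical orbits, which has to be reconstructed in the presence of noise. This
was done for interval maps in \cite{KK,BY92,BaV}, and then by Shen \cite{Sh}
under a summability condition. It was done by Benedicks and Viana \cite{BeV} for
strongly dissipative H\'enon-like attractors.

The obstacle to a general theorem is a gap between two time scales. With noise
of size $\ep$, a random orbit can be compared directly with a true orbit for
$c\log(1/\ep)$ iterates. A ball of radius $\ep$ needs $C\log(1/\ep)$ iterates
to spread out, and $C$ is much larger than $c$. Near a tangency, true orbits may
be focused on a set far thinner than $\ep$, which random orbits will miss. It is
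therefore conceivable that noise creates traps from which all true orbits escape
quickly.

In this paper we bridge the gap for $C^\infty$ maps. We obtain a criterion for
stochastic stability which is stated in terms of the unperturbed map alone, and
which makes no reference to cone fields or critical sets.

\subsection{Non-uniformly hyperbolic attractors}

Let $M$ be a compact connected Riemannian manifold without boundary, of
dimension $d\ge1$, and let $\Leb$ be its volume. Let $f:M\to M$ be a $C^\infty$
map, not necessarily invertible, and let $U$ be an open set with
$f(\overline U)\subset U$. We compare probability measures using the distance
\[
\dW(\mu,\nu)=\sup\Big\{\int\varphi\,d\mu-\int\varphi\,d\nu:\
\varphi\text{ is $1$-Lipschitz}\Big\},
\]
which induces the weak$^*$ topology.

A path $\sigma:[0,1]\to U$ is \emph{unstable} if there are paths $\sigma_{-l}$
in $U$, $l\ge0$, with $\sigma_0=\sigma$ and
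$f\circ\sigma_{-l-1}=\sigma_{-l}$, whose diameters tend to zero exponentially
fast. A path \emph{$\delta$-covers} an arc $\gamma$ if the image of one of its
subpaths is at Hausdorff distance less than $\delta$ from $\gamma$. We consider
three conditions.

\begin{enumerate}
\item[(a)] \emph{Instability of every orbit:} there are $\chi_0>0$ and $n_0$
such that
\[
\max_{0\le i<j\le n}\|Df^{j-i}(f^ix)\|\ge e^{\chi_0n}
\qquad\text{for all $x\in U$ and $n\ge n_0$.}
\]
\item[(b)] \emph{Tempered hyperbolicity on a set of positive length:} there are
an invariant probability $\mu$, a compact embedded $C^1$ arc $\gamma\subset U$, a
compact set $\Gamma\subset\gamma$ of positive length, and constants $\chi>0$,
$C\ge1$ as follows. First,
\[
\omega(t):=\sup_{y\in\Gamma}\ \sup_{n\ge t}\
\dW\Big(\frac1n\sum_{k<n}\delta_{f^ky},\,\mu\Big)\longrightarrow0
\qquad\text{as }t\to\infty.
\]
Second, each $y\in\Gamma$ has splittings $T_{f^ky}M=E^u_k\oplus E^s_k$, $k\ge0$,
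with $E^u_0=T_y\gamma$, $Df(E^u_k)=E^u_{k+1}$ and $Df(E^s_k)\subset E^s_{k+1}$,
such that for $0\le i\le j$ and $L_j=C(j+1)^C$
\[
\|Df^{j-i}|E^s_i\|\le L_je^{-\chi(j-i)},\quad
\|Df^{j-i}|E^u_i\|\ge L_j^{-1}e^{\chi(j-i)},\quad
\angle(E^u_j,E^s_j)\ge L_j^{-1}.
\]
\item[(c)] \emph{Unstable paths accumulate on $\gamma$:} for every ergodic
invariant probability $\nu$ on $U$ and $\nu$-almost every $x$, every
non-constant unstable path $\sigma$ with $\sigma(0)=x$, and every $\delta>0$,
some iterate $f^l\circ\sigma$ $\delta$-covers $\gamma$.
\end{enumerate}

Condition (a) lets an orbit lose all its expansion, for instance by hitting a
critical point. It follows from exponential convergence of volume, and also from
non-uniform expansion with an exponential tail (Proposition~\ref{p.a}).
Condition (b) concerns only a set of positive length. Condition (c) is an
irreducibility requirement. Like the mostly contracting condition in \cite{AAV},
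it is imposed on all unstable manifolds.

\subsection{Statement of results}

A \emph{random perturbation} of $f$ is a $C^\infty$ map
$F:M\times\RR^p\to M$ such that $F(x,0)=f(x)$ and $\partial_tF(x,0)$ is onto for
every $x$. We write $f_t=F(\cdot,t)$, and let $\theta_\ep$ be the uniform
distribution on the ball $\{|t|\le\ep\}$. Additive noise, $f_t(x)=f(x)+t$, is
the basic example. For small $\ep$ there are \emph{stationary} probabilities on
$U$, that is, solutions of $\mu^\ep=\int(f_t)_*\mu^\ep\,d\theta_\ep(t)$. We call
$f$ \emph{stochastically stable} in $U$, with limit $\mu$, if for every random
perturbation all these measures converge to $\mu$ as $\ep\to0$.

\begin{maintheorem}\label{t.A}
If $f$ satisfies \emph{(a)--(c)}, then $f$ is stochastically stable in $U$, with
limit $\mu$. More precisely, for every random perturbation there is $\kappa>0$
such that, for small $\ep$, every stationary probability $\mu^\ep$ on $U$
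satisfies
\[
\dW(\mu^\ep,\mu)\le\ep^\kappa+\omega(\ep^{-\kappa}).
\]
\end{maintheorem}

On surfaces the hypotheses take a more familiar form. Let $\mu$ be an ergodic
\emph{SRB measure} of a surface diffeomorphism: it has one positive and one
negative exponent, and absolutely continuous conditional measures on unstable
manifolds. Given $\chi>0$, let $L(x)$ be the least $L\ge1$ such that
$\angle(E^u_x,E^s_x)\ge1/L$ and
\[
\|Df^k|E^s_x\|\le Le^{-\chi k},\qquad \|Df^{-k}|E^u_x\|\le Le^{-\chi k}
\qquad\text{for all }k\ge0.
\]
We say that $\mu$ has \emph{exponential tails} if $\mu\{L>e^t\}\le Ce^{-ct}$ for
some $\chi,c,C>0$ and all $t\ge0$. Tail conditions of this nature underlie
Young's towers \cite{Y98} and the strong positive recurrence of Buzzi, Crovisier
and Sarig \cite{BCS}. An \emph{unstable separatrix} of a periodic saddle $q$ is
a branch of $W^u(q)\setminus\{q\}$.

\begin{maincorollary}\label{c.B}
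Let $f$ be a $C^\infty$ surface diffeomorphism with $|\det Df|\le1$ on $U$, and
let $\mu$ be an ergodic SRB measure on $U$ with exponential tails. Suppose that
each unstable separatrix of each periodic saddle in $U$ crosses $W^s(y)$
transversally, for a set of $y$ of positive $\mu$-measure. Suppose also that one
of the following holds.
\begin{enumerate}
\item There are $c,C>0$ such that, for all $n$ and all Lipschitz $\varphi,\psi$
with $\supp\psi\subset U$,
\[
\Big|\int\psi\cdot\varphi\circ f^n\,d\Leb-\int\psi\,d\Leb\int\varphi\,d\mu\Big|
\le Ce^{-cn}\|\varphi\|_{\Lip}\|\psi\|_{\Lip}.
\]
\item There are $\chi,c,C>0$ with
$\Leb\{x\in U:\|Df^n(x)\|<e^{\chi n}\}\le Ce^{-cn}$ for all $n$.
\item We have $|\det Df|<1$ on $\overline U$, and some iterate of $U$ lies in a
compact set $\Delta\subset U$ whose boundary is contained in finitely many
compact arcs of $W^u(q)\cup W^s(q)$. Here $q$ is a periodic saddle such that
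$W^s(q)$ crosses $W^u(y)$ transversally, for a set of $y$ of positive
$\mu$-measure.
\end{enumerate}
Then $f$ is stochastically stable in $U$, with limit $\mu$. If, in addition,
$\mu$ has exponential decay of correlations for Lipschitz functions, then
$\dW(\mu^\ep,\mu)\le\ep^\kappa$ for some $\kappa>0$ and all small $\ep$.
\end{maincorollary}

The Jacobian is not required to be small, and nothing is assumed about the
number or the order of the tangencies. In dimension one all three conditions
follow from the rate of mixing.

\begin{maincorollary}\label{c.C}
Let $f$ be a $C^\infty$ map of the circle, and let $I\subset U$ be a compact
interval with $f(I)=I$ and $f^k(U)\subset I$ for some $k$. Suppose that $f|I$ is
topologically exact, has no neutral periodic point, and has non-flat critical
points, all interior to $I$. If $f|I$ has an exponentially mixing absolutely
continuous invariant probability $\mu$, then $f$ is stochastically stable in
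$U$, and $\dW(\mu^\ep,\mu)\le\ep^\kappa$ for some $\kappa>0$ and all small
$\ep$.
\end{maincorollary}

The circle serves only to contain a neighborhood of $I$. By a theorem of
Rivera-Letelier \cite{RL}, the maps in Corollary~\ref{c.C} are the topological
Collet--Eckmann maps. With several critical points these need not satisfy Shen's
condition $\sum_n|Df^n(v)|^{-1}<\infty$ at the critical values $v$, so the
corollary is not contained in \cite{Sh}. In the other direction, \cite{Sh} needs
less smoothness, covers some slowly mixing maps, and gives convergence of
densities.

Our results have two limitations. Theorem~\ref{t.A} allows only one expanding
direction and uses $C^\infty$ smoothness, so it does not contain the theorem of
\cite{AAV}. Also, we do not verify the hypotheses of Corollary~\ref{c.B} for the
Benedicks--Carleson attractors, although alternative (3) is modeled on their
geometry and exponential return estimates for them are known \cite{BY00}. We
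therefore do not claim a new proof of \cite{BeV}.

Section~\ref{s.random} fixes notation and proves a polynomial approximation
lemma. In Section~\ref{s.stab} we reduce Theorem~\ref{t.A} to three
propositions, which are proved in Sections~\ref{s.growth}, \ref{s.paths}
and~\ref{s.shadow}. The first of them is the main novelty. The second uses
Yomdin's rescaling idea \cite{Yo}, in a way related to Burguet's geometric times
\cite{Bu}. The third is a version with noise of Katok's shadowing in Lyapunov
charts \cite{Ka}. The corollaries are proved in Section~\ref{s.classes}.

\section{Random perturbations}\label{s.random}

From now on a random perturbation is fixed, and we set
\[
N=\log(1/\ep),\qquad K=3/\chi_0 .
\]
``Small $\ep$'' always means uniformly in the points and sequences under
consideration. A sequence $\un t=(t_0,t_1,\dots)$ with $|t_k|\le\ep$ and a point
$x_0=x$ determine a random orbit $x_{k+1}=f_{t_k}(x_k)$. We write
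\[
D_{i,j}(\un t)=D(f_{t_{j-1}}\circ\dots\circ f_{t_i})(x_i).
\]
Probabilities refer to independent $t_k$ with law $\theta_\ep$. On sequences we
use the norm $\max_k|t_k|$.

\subsection{Polynomial approximation}

Given a reference sequence $\un t^*$ with orbit $(x^*_k)$, we use the
exponential charts at the points $x_k^*$, together with the variable
$s=\un t-\un t^*$. One step of the dynamics then reads
$(w,s)\mapsto(\Psi_k(w,s),s)$, with $\Psi_k(0,0)=0$. Fix
$\Lambda\ge\max\{1,\chi_0\}$ such that $e^\Lambda$ bounds the derivative of all
these maps on a fixed neighborhood of the origin, and also the derivative of $F$
for small $t$. Their derivatives of each higher order are uniformly bounded.
Induction with the chain rule shows that a composition $\Phi$ of $l$ consecutive
steps satisfies
\begin{equation}\label{e.der}
\|D^r\Phi\|\le C_re^{r\Lambda l}\qquad(r\ge1),
\end{equation}
as long as the orbits remain in the charts.

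The next lemma is the reason for assuming infinite smoothness. Its point is that
the degree does not depend on $\ep$.

\begin{Lemma}\label{l.poly}
Given $\beta\in(0,1)$, there is $D$ such that the following holds for small
$\ep$. Take $x$, a reference sequence $\un t^*$, integers
$0\le i\le\tau\le KN$, and unit vectors $v,v'$ at $x_i^*,x^*_\tau$. There is a
polynomial $P$ in $(t_0,\dots,t_{\tau-1})$, of degree at most $D$, such that
\[
\big|P(\un t)-\langle D_{i,\tau}(\un t)v,v'\rangle\big|\le1
\]
whenever the orbit of $x$ under $\un t$ satisfies
$d(x_k,x_k^*)\le\ep^{\beta/2}$ for all $k\le\tau$. Here $D_{i,\tau}$ is read in
the charts along the reference orbit.
\end{Lemma}

\begin{proof}
Let $\delta=\ep^{\beta/2}$ and $S=\lfloor\beta N/8\Lambda\rfloor$, so that
$e^{\Lambda S}\le\delta^{-1/4}$. Divide $[0,\tau]$ into at most $q$ intervals of
length at most $S$, with $i$ among the endpoints and $q$ depending only on
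$\beta,K,\Lambda$. The composition $\Phi(w,s)$ over each interval is defined for
$|w|,|s|\le2\delta$. Replace $\Phi$ and $\partial_w\Phi$ by their Taylor
polynomials of degree $r$ at the origin. By \eqref{e.der}, for fixed $r$ and
small $\ep$ the errors are at most
\[
C\,e^{(r+2)\Lambda S}(2\delta)^{r+1}\le\delta^{r/2}.
\]

Compose the Taylor polynomials of the maps $\Phi$, starting from $w=0$. This
gives an approximate orbit at the endpoints of the intervals, depending
polynomially on $s$. By induction it differs from the actual orbit by at most
$qe^{\Lambda KN}\delta^{r/2}$. For large $r$ this is less than $\delta$, so the
approximate orbit stays in the domain of the estimates.

Now evaluate the Taylor polynomials of the maps $\partial_w\Phi$ along the
approximate orbit, and multiply those belonging to the intervals between $i$ and
$\tau$. The product is a polynomial in $s$ whose degree is bounded in terms of
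$q$ and $r$. It differs from $D_{i,\tau}(\un t)$ by at most
$e^{4\Lambda KN}\delta^{r/2}=\ep^{r\beta/4-4\Lambda K}$. It suffices to take
$r\ge16\Lambda K/\beta$.
\end{proof}

\subsection{Two facts about convex bodies}

The first is the Remez inequality of Brudnyi and Ganzburg \cite{BG}. If
$V\subset\RR^h$ is a convex body, $W\subset V$ has positive volume, and $P$ is a
polynomial of degree at most $D$, then
\begin{equation}\label{e.remez}
\sup_V|P|\le\Big(4h\,\frac{|V|}{|W|}\Big)^{D}\sup_W|P|.
\end{equation}

For the second, let $\K\subset\RR^h$ be a symmetric convex body and let
$L:\RR^h\to\RR^d$ be linear and onto. Let $\phi$ be the density of $L\zeta$ when
$\zeta$ is uniform in $\K$. It is even, and $\phi^{1/(h-d)}$ is concave on $L\K$
by Brunn's theorem \cite{Ga}; if $h=d$, it is constant there. Hence $\phi$ is
largest at $0$, and
\begin{equation}\label{e.brunn}
\phi(0)\ge\frac1{|L\K|},\qquad
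\phi\ge\Big(1-\frac1{2h}\Big)^{h-d}\phi(0)\ge\frac{\phi(0)}2
\quad\text{on }\frac1{2h}L\K.
\end{equation}

\section{Stochastic stability}\label{s.stab}

We shall show that a random orbit, wherever it starts, has probability
$\ep^{o(1)}$ of entering within $O(N)$ steps a stretch of length $\ep^{-\kappa_1}$
with the right statistics. Such stretches then occupy almost all of the time.

\subsection{The main steps}

Each of the next three propositions uses one of the three conditions. By the
first, random orbits inherit enough instability to amplify the noise beyond
macroscopic size.

\begin{Proposition}\label{p.growth}
Assume \emph{(a)}. There is $C_0$ such that, for every $\beta\in(0,1/5)$, small
$\ep$ and every $x\in U$, with probability at least $\ep^{C_0\beta}$ there are
$0\le i<j\le KN$ with $\|D_{i,j}(\un t)\|\ge\ep^{-1-\beta/2}$.
\end{Proposition}

By the second, such amplification carries a segment of noise along $\gamma$.

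\begin{Proposition}\label{p.cover}
Assume \emph{(c)}, and let $\beta,\delta_1>0$. The following holds for small
$\ep$. Let $x\in U$, let $z(s)$, $s\in[0,1]$, be an affine segment in the unit
ball of $\RR^p$, and let $\un t$ be any sequence with $|t_j|\le\ep$. Set
$\alpha_0(s)=F(x,\ep z(s))$ and $\alpha_{j+1}=f_{t_j}\circ\alpha_j$. If
$|\alpha_\tau'(0)|\ge\ep^{-\beta/3}$ for some $\tau\le KN$, then $\alpha_j$
$\delta_1$-covers $\gamma$ for some $j\le\tau+\beta N$.
\end{Proposition}

By the third, a definite part of such a path follows the orbits of $\Gamma$ for a
polynomially long time.

\begin{Proposition}\label{p.shadow}
Assume \emph{(b)}. There are $\delta_1,\kappa_1,c_1,C_1>0$ such that the
following holds for small $\ep$, with $n_\ep=\lfloor\ep^{-\kappa_1}\rfloor$. Let
$\alpha:[0,1]\to U$ be a $C^1$ path with $|\alpha'|\le V$ which
$\delta_1$-covers $\gamma$, and let $\un t$ be any sequence with
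$|t_k|\le\ep$. Then there is a set of $s$, of measure at least $c_1/V$, for
which the random orbit $(x_k)$ of $\alpha(s)$ satisfies
\begin{equation}\label{e.follow}
\sum_{k<n_\ep}d(x_k,f^ky)\le C_1\qquad\text{for some }y\in\Gamma.
\end{equation}
\end{Proposition}

\subsection{Reaching the good set}

\begin{Lemma}\label{l.reach}
Assume \emph{(a)--(c)}, and let $a>0$. For small $\ep$ and every $x\in U$, with
probability at least $\ep^a$ there is $j\le(K+1)N$ such that
$(x_{j+k})_{k\ge0}$ satisfies \eqref{e.follow}.
\end{Lemma}

\begin{proof}
Fix a small $\beta>0$. In Proposition~\ref{p.growth} we may require $i\ge1$, at
the cost of a factor $e^{-\Lambda}$ in the norm. So there is a fixed $i\ge1$ such
that, with probability at least $\ep^{C_0\beta}/KN$,
\begin{equation}\label{e.big}
\|D_{i,j}(\un t)\|\ge e^{-\Lambda}\ep^{-1-\beta/2}
\quad\text{for some }j\le KN.
\end{equation}
With at least the same probability, the parameters other than $t_{i-1}$ are such
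that \eqref{e.big} holds for \emph{some} value of $t_{i-1}$. Fix such
parameters. Write $t_{i-1}=\ep z$ with $|z|\le1$, and regard $x_j$ as a function
$X_j(z)$. We have $DX_j=\ep D_{i,j}\,\partial_tF$, and $\partial_tF$ is
uniformly onto. Hence $\|DX_j(z)\|\ge\ep^{-\beta/3}$ for some $z$ and some
$j\le KN$.

Let $\tau$ be the first such $j$, and let $z^*$ be a corresponding point. Then
\[
\|DX_j(z)\|\le V:=\ep^{-(\Lambda+1)\beta}
\qquad\text{for all $|z|\le1$ and $i\le j\le\tau+\beta N$.}
\]
Let $e$ be a unit vector most expanded by $DX_\tau(z^*)$. For one of the two
points $z_1=\pm e$ we have $|DX_\tau(z^*)(z_1-z^*)|\ge\ep^{-\beta/3}$. Put
$z(s)=z^*+s(z_1-z^*)$. By Proposition~\ref{p.cover}, there is
$j\in[i,\tau+\beta N]$ such that $s\mapsto X_j(z(s))$ $(\delta_1/2)$-covers
$\gamma$.

Let $\varrho=\delta_1/4V$. For each $z_2$ in the unit ball, the path
\[
s\longmapsto X_j\big((1-\varrho)z(s)+\varrho z_2\big)
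\]
is within $\delta_1/2$ of the previous one. So it $\delta_1$-covers $\gamma$, and
its speed is at most $2V$. Proposition~\ref{p.shadow} gives a set of $s$ of
measure at least $c_1/2V$ for which the orbit from time $j$ satisfies
\eqref{e.follow}. For fixed $s$, the map
$z_2\mapsto(1-\varrho)z(s)+\varrho z_2$ has Jacobian $\varrho^p$. Integrating in
$s$ and $z_2$, we find that the good values of $z$ have probability at least
$\varrho^pc_1/2V$.

Altogether, the probability we want is at least $\ep^{C_2\beta}$ for small
$\ep$, where $C_2=C_0+(p+1)(\Lambda+1)+1$. As $C_2$ does not depend on $\beta$,
we can choose $\beta\le a/C_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.A}}

Let $n=n_\ep$ and $w=\omega(\sqrt n)$. Take a $1$-Lipschitz function $\varphi$
with $\int\varphi\,d\mu=0$, so that $|\varphi|\le\diam M$. Write
$S_l=\sum_{k<l}\varphi(x_k)$.

Apply Lemma~\ref{l.reach} with $a=\kappa_1/5$, so that $\ep^a\ge n^{-1/4}$. On
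the event in that lemma,
\begin{equation}\label{e.budget}
S_l\le B+lw\qquad\text{for all }l\le n,
\end{equation}
where $B=C\sqrt n$ for a constant $C$. Indeed, the first $j$ terms contribute
$O(N)$, and replacing the others by the values $\varphi(f^ky)$ costs at most
$C_1$. Moreover $\sum_{k<l'}\varphi(f^ky)\le\sqrt n\,\diam M+l'w$ for every
$l'$, by the definition of $\omega$.

Define a \emph{run} to last until the first $l\le n$ at which \eqref{e.budget}
fails, or until $l=n$ if it never fails. Its length is a stopping time. Whatever
the starting point, the expected length is at least $n^{-1/4}\cdot n=n^{3/4}$.
Throughout a run, including its last step, $S_l\le B+\diam M+lw$.

Start with $x_0$ distributed according to $\mu^\ep$, and begin a new run whenever
one ends. Let $R$ be the number of runs begun before time $m$. Their total length
is at most $m+n$. Whether a run begins before time $m$ is known when it begins,
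so the strong Markov property gives $n^{3/4}\,\mathbb E(R)\le m+n$. By
stationarity,
\[
m\int\varphi\,d\mu^\ep=\mathbb E(S_m)\le(B+\diam M)\,\frac{m+n}{n^{3/4}}+mw.
\]
Divide by $m$, let $m\to\infty$, and take the supremum over $\varphi$. We obtain
$\dW(\mu^\ep,\mu)\le C'n^{-1/4}+\omega(\sqrt n)$. This proves the theorem, with
$\kappa=\kappa_1/5$. \qed

\section{Instability of random orbits}\label{s.growth}

Here we prove Proposition~\ref{p.growth}. Fix $x\in U$, and set
\[
n=\lceil2N/\chi_0\rceil\le KN,\qquad T=\lfloor N/6\Lambda\rfloor,\qquad
A(\un t)=\max_{0\le i\le j\le n}\|D_{i,j}(\un t)\|.
\]
By (a), $A\ge\ep^{-2}$ when all the parameters vanish. We switch the noise on in
blocks of length $T$, one block at a time. The number of blocks is bounded, so we
can afford a small power of $\ep$ in probability at each of them.

\begin{Lemma}\label{l.block}
Given $\beta\in(0,1/5)$, there is $D_1$ such that the following holds for small
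$\ep$. Fix a block of at most $T$ consecutive indices in $[0,n)$, and fix the
parameters outside it. Let $\ep^{-1}\le H\le\ep^{-1-\beta}$. If $A\ge H$ when
the parameters in the block vanish, then $A\ge HN^{-D_1}$ with probability at
least $\ep^{3d\beta}$ over the parameters in the block.
\end{Lemma}

\begin{proof}
Let the block be $[b,b')$. Write its parameters as $\ep\zeta$, where $\zeta$ is
uniform in the product $\K\subset\RR^h$ of $b'-b$ unit balls. Thus
$h=p(b'-b)\le pN$, and $\K$ is the unit ball of our norm. We regard $x_j$ and
$D_{i,j}$ as functions of $\zeta$. Let $\K_0=\frac1{4h}\K$.

\smallskip
\emph{Step 1: a reference orbit.} Let $\tau$ be the least integer such that
$\|D_{i,\tau}(\zeta^*)\|\ge H$ for some $i\le\tau$ and some $\zeta^*\in\K_0$.
Since $0\in\K_0$, it exists and $\tau\le n$. Fix such $i$ and $\zeta^*$. By
minimality, $\|D_{l,j}(\zeta)\|\le e^\Lambda H$ for all $l\le j\le\tau$ and all
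$\zeta\in\K_0$. The derivative of $x_j$ with respect to one entry of $\zeta$ is
either zero or of the form $\ep D_{l,j}\,\partial_tF$. As $\K_0$ is convex,
\begin{equation}\label{e.lip}
\zeta\mapsto x_j(\zeta)\ \text{ is $CN\ep^{-\beta}$-Lipschitz on $\K_0$, for all }
j\le\tau.
\end{equation}

\smallskip
\emph{Step 2: a large convex set.} Read $x_{b'}(\zeta)$ in the chart at
$x_{b'}(0)$, and let $L$ be its derivative at $\zeta=0$. This linear map is onto,
because the last entry of $\zeta$ acts through $\ep\,\partial_tF$. By
\eqref{e.der},
\begin{equation}\label{e.lin}
|x_{b'}(\zeta)-L\zeta|\le C\ep^2e^{2\Lambda T}\le\ep^{3/2}
\qquad\text{for all }\zeta\in\K.
\end{equation}
Put $\rho=\ep^{2\beta}$ and
\[
Q=(1-2\rho)\zeta^*+\rho\K_0,\qquad Q^+=\zeta^*+3\rho\K_0 .
\]
Then $Q\subset(1-\rho)\K_0$ and $Q\subset Q^+\subset2\K_0$. Define the convex
sets
\[
E=\{\zeta\in\K:L\zeta\in LQ\},\qquad E^+=\{\zeta\in\K:L\zeta\in LQ^+\}.
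\]
The second contains $E$ and $\zeta^*$. By \eqref{e.brunn},
\begin{equation}\label{e.vol}
\frac{|E|}{|\K|}\ge\frac12\Big(\frac\rho{4h}\Big)^d,\qquad
|E^+|\le2\cdot3^d\,|E|.
\end{equation}
The exponent here is $d$ and not $h$. This is what makes the argument possible.

\smallskip
\emph{Step 3: orbits from $E$ follow the reference orbit.} We claim that
\begin{equation}\label{e.tube}
d\big(x_j(\zeta),x_j(\zeta^*)\big)\le\ep^{\beta/2}
\qquad\text{for all $\zeta\in E$ and $j\le\tau$.}
\end{equation}
For $j\le b'$ the distance is at most $2\ep e^{\Lambda T}\le\ep^{\beta/2}$. For
later times, choose $\zeta'\in Q$ with $L\zeta'=L\zeta$. By \eqref{e.lin}, the
points $x_{b'}(\zeta')$ and $x_{b'}(\zeta)$ are $O(\ep^{3/2})$ apart. Since
$t\mapsto F(\cdot,t)$ is uniformly a submersion, we can change the last entry of
$\zeta'$ by $O(\ep^{1/2})$ to obtain $\zeta''$ with
\[
x_{b'}(\zeta'')=x_{b'}(\zeta).
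\]
As $\beta<1/5$, the change is smaller than $\rho/4h$. Hence $\zeta''\in\K_0$ and
$|\zeta''-\zeta^*|\le\rho$. The orbits of $\zeta$ and $\zeta''$ coincide from
time $b'$ on. So \eqref{e.lip} bounds the distance in \eqref{e.tube} by
$CN\ep^{-\beta}\rho\le\ep^{\beta/2}$, as claimed.

\smallskip
\emph{Step 4: the Remez inequality.} Choose unit vectors with
$\langle D_{i,\tau}(\zeta^*)v,v'\rangle\ge H$. By \eqref{e.tube} and
Lemma~\ref{l.poly}, there is a polynomial $P(\zeta)$ of degree at most
$D=D(\beta)$ which is within $1$ of $\langle D_{i,\tau}(\zeta)v,v'\rangle$ on
$E\cup\{\zeta^*\}$. Let $H'$ be a median of $|P|$ on $E$. Apply \eqref{e.remez}
with $V=E^+$ and $W=E\cap\{|P|\le H'\}$. Using \eqref{e.vol} we get
\[
H-1\le|P(\zeta^*)|\le(16\cdot3^dh)^DH'.
\]
On at least half of $E$ we have $|P|\ge H'$. There, allowing a factor $2$ for the
charts, $\|D_{i,\tau}\|\ge(H'-1)/2\ge HN^{-D-1}$. By \eqref{e.vol}, half of $E$
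has probability at least $\ep^{3d\beta}$ when $\ep$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.growth}]
Divide $[0,n)$ into $q\le7\Lambda K+1$ blocks of length at most $T$, and let
$H_l=\ep^{-1-\beta}N^{-lD_1}$. For small $\ep$ we have
$H_q\ge\ep^{-1-\beta/2}$. Let $p_l$ be the probability that $A\ge H_l$ when the
parameters are random in the first $l$ blocks and zero in the others. Then
$p_0=1$ by (a). Lemma~\ref{l.block} and Fubini's theorem give
$p_{l+1}\ge\ep^{3d\beta}p_l$. So the proposition holds with
$C_0=3d(7\Lambda K+1)$.
\end{proof}

\section{Accumulation on unstable paths}\label{s.paths}

We now prove Proposition~\ref{p.cover}. Embed $M$ isometrically in a Euclidean
space, and extend maps to a tubular neighborhood by composing with the
nearest-point projection. For a $C^r$ path $\xi$ on $[0,1]$, let
$|\xi|_r=\max_{1\le i\le r}\|D^i\xi\|_\infty$. Taylor's formula and the
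equivalence of norms on polynomials give a constant $B_r\ge1$ with
\begin{equation}\label{e.interp}
|\xi|_r\le B_r\big(\diam\xi+\|D^r\xi\|_\infty\big).
\end{equation}

\subsection{Pieces of definite size}

Let $\eta=\beta/6K$. Choose $r>2\Lambda/\eta$, and then an integer $S$ so large
that
\[
e^{\eta S}\ge2\qquad\text{and}\qquad e^{r\eta S}\ge4B_re^{\Lambda S}.
\]
Let $G$ be a composition of $S$ of the maps $f_t$. Each derivative
$D^i(G\circ\xi)$ is $DG\cdot D^i\xi$ plus terms which are at least quadratic in
the derivatives of $\xi$. So there is $\delta\in(0,1)$, independent of $\ep$, such
that $|\xi|_r\le\delta$ implies $|G\circ\xi|_r\le2e^{\Lambda S}\delta$.

Let $G_k$ be the composition with $\alpha_{(k+1)S}=G_k\circ\alpha_{kS}$. Set
$\xi_0=\alpha_0$, which has $|\xi_0|_r=O(\ep)\le\delta$. Define inductively
\[
\xi_{k+1}(s)=G_k\circ\xi_k(s/a_k),\qquad s\in[0,1],
\]
where $a_k$ is the least number $\ge2$ for which $|\xi_{k+1}|_r\le\delta$. Then
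$2\le a_k\le2e^{\Lambda S}$, and $\xi_k(s)=\alpha_{kS}(s/A_k)$ with
$A_k=a_0\cdots a_{k-1}$.

Call the index $k+1$ \emph{large} if $a_k>e^{\eta S}$. In that case minimality
gives $|\xi_{k+1}|_r=\delta$, while
\[
\|D^r\xi_{k+1}\|_\infty\le2e^{\Lambda S}\delta\,a_k^{-r}\le\delta/2B_r.
\]
By \eqref{e.interp},
\begin{equation}\label{e.large}
\diam\xi_k\ge\delta/2B_r\qquad\text{for every large index $k$.}
\end{equation}

Let $\bar k=\lfloor\tau/S\rfloor$. The hypothesis on $\alpha_\tau'(0)$ gives
$A_{\bar k}\ge e^{-\Lambda S}\ep^{-\beta/3}$, that is,
\[
\sum_{k<\bar k}\log a_k\ge\beta N/3-\Lambda S.
\]
The terms with $a_k\le e^{\eta S}$ contribute at most $\eta KN=\beta N/6$, and
every term is bounded by $\Lambda S+1$. Hence there are at least $cN$ large
indices $k\le\bar k$, where $c>0$ does not depend on $\ep$.

\subsection{Passing to the limit}

Suppose that the proposition fails along a sequence $\ep\to0$. For the
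corresponding counterexamples, consider the measures
\[
\nu_\ep=\frac1N\sum_{j\le\tau}\delta_{\alpha_j(0)},\qquad
\nu'_\ep=\frac1N\sum_{k\le\bar k,\ k\text{ large}}\delta_{\xi_k(0)}\ \le\ \nu_\ep .
\]
Along a subsequence they converge to finite measures $\nu'\le\nu$ on
$f(\overline U)$, with $\nu'\ne0$. The measure $\nu$ is $f$-invariant, since
$(\alpha_j(0))_j$ is an $O(\ep)$-pseudo-orbit. Some ergodic component of $\nu$
gives positive mass to $\supp\nu'$. We can therefore choose $x_*\in\supp\nu'$ to
which the conclusion of (c) applies.

Every neighborhood of $x_*$ contains $\xi_k(0)$ for a number of large indices
$k\le\bar k$ that tends to infinity as $\ep\to0$. Choose such indices
$k=k(\ep)\to\infty$ with $\xi_k(0)\to x_*$. For each fixed $l\ge0$, the path
\[
s\longmapsto\alpha_{kS-l}(s/A_k),\qquad s\in[0,1],
\]
has speed at most $e^{\Lambda S}\delta\,2^{-l/S}$, because all $a_j\ge2$. By the
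Arzel\`a--Ascoli theorem and a diagonal argument, we may assume that these paths
converge uniformly to paths $\sigma_{-l}$, for all $l$. The limits satisfy
$f\circ\sigma_{-l-1}=\sigma_{-l}$, and their diameters decay exponentially. Thus
$\sigma_0$ is an unstable path starting at $x_*$. It is not constant, by
\eqref{e.large}.

By (c), some $f^l\circ\sigma_0$ $(\delta_1/2)$-covers $\gamma$. This path is the
uniform limit of the paths $s\mapsto\alpha_{kS+l}(s/A_k)$. So for small $\ep$ in
our sequence, $\alpha_{kS+l}$ $\delta_1$-covers $\gamma$, and
$kS+l\le\tau+\beta N$. This contradiction proves Proposition~\ref{p.cover}. \qed

\section{Shadowing and distortion control}\label{s.shadow}

In this section we prove Proposition~\ref{p.shadow}. Shrinking $\Gamma$, we
assume that it avoids the endpoints of $\gamma$. All constants are uniform in
$y\in\Gamma$, and we write $y_k=f^ky$.

\subsection{Lyapunov charts}

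Let $\lambda=e^{-\chi/4}$. For $u\in E^u_k$ and $v\in E^s_k$ put
\[
\|u\|_k=\sum_{j=0}^k\lambda^{-2j}|u_{-j}|,\qquad
\|v\|_k=\sum_{j\ge0}\lambda^{-2j}|Df^jv|,\qquad
\|u+v\|_k=\max\{\|u\|_k,\|v\|_k\},
\]
where $u_{-j}\in E^u_{k-j}$ is the preimage of $u$. In these norms $Df$ contracts
$E^s_k$ by at least $\lambda^2$, and expands $E^u_k$ by a factor
$a_k\ge\lambda^{-2}$.

In the exponential charts at $y_k$ and $y_{k+1}$, write $f_{t_k}=Df(y_k)+h_k$.
By (b) there is $P\ge2$ such that, with $P_k=P(k+1)^P$, we have
$|w|/2\le\|w\|_k\le P_k|w|$ and, on a ball of fixed Riemannian radius,
\begin{equation}\label{e.chart}
\|h_k(w)\|_{k+1}\le P_k(\|w\|_k^2+\ep),\qquad
\|Dh_k(w)\|\le P_k(\|w\|_k+\ep).
\end{equation}
For the unperturbed map the same bounds hold with $\ep=0$.

Let $\kappa_1=1/20P$ and $n=n_\ep$, so that $\ep\le P_n^{-12}$ for small $\ep$.
Put
\[
\eta=(\lambda-\lambda^2)/8,\qquad r_k=r\lambda^k+P_n^{-6},\qquad\rho=P_n^{-7}.
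\]
If the constant $r>0$ is small enough, then for small $\ep$
\begin{equation}\label{e.sum}
\sum_{k\le n}P_k^2(r_k+\ep)\le\eta.
\end{equation}
Let $B_k=\{\|w\|_k\le r_k\}$. Its two \emph{faces} are the components of
$B_k\cap\{\|u\|_k=r_k\}$, where $w=u+v$ as above.

\subsection{Orbits that follow a given point}

Reduce $r$ so that, for every $y\in\Gamma$, the subarc $\gamma_y$ of radius $4r$
about $y$ lies in $\{\|v\|_0\le r/2\}$ and has endpoints with $|u|\ge3r$, on
opposite sides. Fix a continuous retraction onto $\gamma$ of a neighborhood of
$\gamma$. If $\delta_1$ is small, any path which $\delta_1$-covers $\gamma$ has a
subpath that retracts onto $\gamma_y$, from one endpoint to the other, and stays
as close to $\gamma_y$ as we wish. Since $r\le r_0\le2r$, such a path has a
subpath in $B_0$ joining the two faces. This fixes $\delta_1$.

On $B_k$ we have $\|h_k\|_{k+1}\le2\eta r_k$, by \eqref{e.chart} and
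\eqref{e.sum}. So the image of $B_k$ has stable component at most
$(\lambda^2+2\eta)r_k\le r_{k+1}$. The images of the faces have unstable
component at least $(\lambda^{-2}-2\eta)r_k\ge r_{k+1}$, on opposite sides.
Hence a path in $B_k$ joining the faces has a subpath whose image lies in
$B_{k+1}$ and joins its faces.

Let $w_k(s)=u_k(s)+v_k(s)$ be the coordinates of the random orbit of $\alpha(s)$.
On the faces of $B_n$ we have $|u|\ge r_n/P_n\ge\rho$. By induction there is an
interval $J(y)\subset[0,1]$ such that
\[
w_k(s)\in B_k\quad(k\le n)\qquad\text{and}\qquad|u_n(s)|\le\rho
\qquad\text{for }s\in J(y),
\]
and $u_n$ takes the two values of length $\rho$ at the endpoints of $J(y)$. Each
$s\in J(y)$ satisfies \eqref{e.follow}, since $\sum_{k<n}2r_k$ is bounded by a
constant $C_1$.

Write $\sigma(y)=\|Df^n|E^u_0\|$, in the Riemannian norm. By \eqref{e.chart} and
\eqref{e.sum}, on $J(y)$ we have
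\[
\|w_n'\|_n\le\prod_{k<n}\big(a_k+P_k(r_k+\ep)\big)\cdot2P_0V
\le4P_0V\prod_{k<n}a_k .
\]
On the line $E^u_n$, the ratio between $\|\cdot\|_n$ and $|\cdot|$ is
$\sigma(y)^{-1}\prod_{k<n}a_k$. Therefore $|u_n'|\le4P_0V\sigma(y)$, and
\begin{equation}\label{e.length}
|J(y)|\ge\frac{\rho}{2P_0V\sigma(y)}.
\end{equation}

\subsection{Adding up the intervals}

Let $d_\gamma$ denote the distance along $\gamma$.

\begin{Lemma}\label{l.disjoint}
If $J(y)\cap J(y')\neq\emptyset$, then $d_\gamma(y,y')\le20\rho/\sigma(y)$.
\end{Lemma}

\begin{proof}
Let $(x_k)$ be the random orbit of $\alpha(s)$ for a common parameter $s$. Then
$d(y_k,y_k')\le4r_k$. So the coordinates $\tilde w_k=\tilde u_k+\tilde v_k$ of
$y'_k$ in the charts along $y$ satisfy $\|\tilde w_k\|_k\le4P_kr_k$.

Consider three orbits: $(x_k)$ in the charts along $y$, the same orbit in the
charts along $y'$, and $(y'_k)$ in the charts along $y$. By \eqref{e.chart},
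their stable components all obey
\[
\|v_{k+1}\|_{k+1}\le\lambda^2\|v_k\|_k+P_k(16P_k^2r_k^2+\ep).
\]
Summing, we get $\|v_n\|_n\le C(P_n^3\lambda^n+P_n^{-9})\le\rho$ for small
$\ep$. It follows that $x_n$ is within $2\rho$ of both $y_n$ and $y_n'$, and
hence that $|\tilde u_n|\le5\rho$.

On the other hand, $y'$ is a point of $\gamma$ close to $y$. If $r$ was chosen
small enough, then $\|\tilde v_0\|_0\le\|\tilde u_0\|_0$ and
$d_\gamma(y,y')\le2|\tilde u_0|$. Whenever
$\|\tilde v_k\|_k\le\|\tilde u_k\|_k$, the bounds \eqref{e.chart} with $\ep=0$
give
\[
\|\tilde u_{k+1}\|_{k+1}\ge(a_k-4P_k^2r_k)\|\tilde u_k\|_k,\qquad
\|\tilde v_{k+1}\|_{k+1}\le(\lambda^2+4\eta)\|\tilde u_k\|_k .
\]
So the cone condition holds for all $k\le n$. By \eqref{e.sum} we conclude that
\[
|\tilde u_n|\ge\tfrac12\sigma(y)|\tilde u_0|\ge\tfrac14\sigma(y)\,d_\gamma(y,y'),
\]
which proves the lemma.
\end{proof}

Consider the closed subarcs of $\gamma$ with center $y\in\Gamma$ and radius
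$20\rho/\sigma(y)$. By Vitali's covering lemma there is a countable set
$Y\subset\Gamma$ whose subarcs are pairwise disjoint and, when enlarged five
times, cover $\Gamma$. Thus $\sum_{y\in Y}200\rho/\sigma(y)\ge|\Gamma|$. By
Lemma~\ref{l.disjoint}, the intervals $J(y)$, $y\in Y$, are pairwise disjoint.
By \eqref{e.length}, their total length is at least $|\Gamma|/(400P_0V)$. This
proves Proposition~\ref{p.shadow}, and completes the proof of Theorem~\ref{t.A}.
\qed

\section{Stochastically stable classes}\label{s.classes}

We first discuss condition (a) and the function $\omega$ in general, and then
prove the corollaries.

\subsection{Instability and rates of convergence}

\begin{Lemma}\label{l.slow}
If \emph{(a)} fails, then for every $\beta>0$ there are arbitrarily large $n$ and
points $x\in U$ such that
\[
\|Df^{j-i}\|\le3e^{\beta n}\quad\text{on }B(f^ix,e^{-4\beta n}),
\qquad\text{for all }0\le i\le j\le n.
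\]
\end{Lemma}

\begin{proof}
There are arbitrarily large $n$ and points $x$ with
$\|Df^{j-i}(f^ix)\|\le e^{\beta n}$ for all $i\le j\le n$. Fix $i$ and argue by
induction on $j$, in the charts along the orbit of $x$. Let $z$ belong to the
ball. By the induction hypothesis, its orbit stays within $3e^{-3\beta n}$ of
that of $f^ix$ before time $j$. So the derivatives of $f$ along the two orbits
differ by $O(e^{-3\beta n})$. Telescoping the two products, we find that the norm
at $z$, in the charts, is at most
\[
e^{\beta n}+n\cdot e^{\beta n}\cdot O(e^{-3\beta n})\cdot O(e^{\beta n})
\le2e^{\beta n}.
\]
The charts are almost isometric at this scale, and the lemma follows.
\end{proof}

\begin{Proposition}\label{p.a}
In any dimension, condition \emph{(a)} follows from alternative \emph{(2)} of
Corollary~\ref{c.B}. It also follows from alternative \emph{(1)}, if $\mu$ is not
a Dirac measure.
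\end{Proposition}

\begin{proof}
Suppose that (a) fails, and let $B=B(fx,e^{-4\beta n})\subset U$ be given by
Lemma~\ref{l.slow}. We have $\|Df^{n-1}\|\le3e^{\beta n}$ on $B$, and $B$ has
volume of order $e^{-4d\beta n}$. For small $\beta$ this contradicts (2).

For (1), take $\psi\ge0$ supported in $B$, with integral $1$ and
$\|\psi\|_{\Lip}=O(e^{4(d+1)\beta n})$. Take $\varphi=d(\cdot,f^nx)$. Then
$\int\psi\cdot\varphi\circ f^{n-1}\,d\Leb\le3e^{-3\beta n}$, whereas
$\int\varphi\,d\mu$ is bounded away from zero. This contradicts (1) when
$4(d+1)\beta<c$.
\end{proof}

\begin{Lemma}\label{l.rate}
Suppose that $\mu$ has exponential decay of correlations for Lipschitz functions.
Then there is $c>0$ such that, for $\mu$-almost every $y$,
\[
W_n(y):=\dW\Big(\frac1n\sum_{k<n}\delta_{f^ky},\,\mu\Big)=O(n^{-c}).
\]
\end{Lemma}

\begin{proof}
Take a partition of unity by $O(h^{-d})$ functions, with supports of diameter at
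most $h$ and Lipschitz norms $O(1/h)$. The $n$-th time average of each has
standard deviation $O(h^{-1}n^{-1/2})$. Hence
$\int W_n\,d\mu=O(h+h^{-d-1}n^{-1/2})$. With $c_0=1/(2d+4)$ and $h=n^{-c_0}$,
this is $O(n^{-c_0})$. Fix an integer $l>2/c_0$. By the Markov inequality and the
Borel--Cantelli lemma, almost surely $W_n\le n^{-c_0/2}$ for all large $n$ of the
form $k^l$. Between $k^l$ and $(k+1)^l$, the quantity $W_n$ varies by $O(1/k)$.
\end{proof}

Under the hypothesis of this lemma we shall choose $\Gamma$ so that the bound is
uniform on it. Then $\omega(t)=O(t^{-c})$, and Theorem~\ref{t.A} gives a H\"older
rate.

\subsection{Surface diffeomorphisms}

We prove Corollary~\ref{c.B}, using the standard theory of Pesin blocks and
invariant manifolds \cite{BP}. On each block, the local stable and unstable
manifolds have uniform size and vary continuously in the $C^1$ topology.

\smallskip
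\emph{Condition} (b). By the tail assumption and the Borel--Cantelli lemma,
$L(f^ky)=O(k^{2/c})$ for $\mu$-almost every $y$. Let $\Pi$ be a compact Pesin
block of positive measure, equal to the support of $\mu|\Pi$. As $\mu$ is an SRB
measure, there is $y_*\in\Pi$ such that a compact arc
$\gamma\subset W^u_{\rm loc}(y_*)$ contains a positive length set of points which
are generic for $\mu$ and satisfy this bound. By Egorov's theorem, the bound and
the convergence of time averages are uniform on a compact subset $\Gamma$ of
positive length. The Oseledets splitting then satisfies (b).

\smallskip
\emph{Condition} (a). Under (1) or (2) this is Proposition~\ref{p.a}. Assume
(3). We first claim that there is $C$ such that
\begin{equation}\label{e.mass}
\mu(B(z,r))\ge r^C
\end{equation}
for all small $r$ and all $z$ in any given compact part of the unstable manifold
of the orbit of $q$. The conditional measures of $\mu$ have positive continuous
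densities along entire unstable manifolds \cite{LY}. Hence $\mu$ dominates a
multiple of an average of arc lengths, taken over a family of arcs which cross
$W^s(q)$ with uniform size and angle. By the inclination lemma, there is
$k=O(\log(1/r))$ such that the $k$-th image of each of these arcs passes within
$r/2$ of $z$. Since $f^k$ is $e^{\Lambda k}$-Lipschitz, a piece of each arc of
length at least a constant times $re^{-\Lambda k}$ is mapped into $B(z,r)$. This
proves \eqref{e.mass}.

Let $f^{k_0}(U)\subset\Delta$. For small $r$, take $k=O(\log(1/r))$ so large that
$f^k(\Delta)$ has smaller area than any ball of radius $r$, and that $f^k$ sends
the stable arcs in $\partial\Delta$ within $r$ of the orbit of $q$. Given
$x\in U$, let $x'=f^{k_0+k}x\in f^k(\Delta)$. The ball $B(x',r)$ must meet
$f^k(\partial\Delta)$. If it meets the image of a stable arc, we apply
\eqref{e.mass} at the orbit of $q$. If it contains $f^kz$, with $z$ in an
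unstable arc, we apply \eqref{e.mass} to $B(z,re^{-\Lambda k})$ and use the
invariance of $\mu$. In both cases $\mu(B(x',3r))\ge r^{C'}$, for a constant $C'$.

Now suppose that (a) fails. Take $x$ and $n$ from Lemma~\ref{l.slow}, and let
$3r=e^{-4\beta n}$. For small $\beta$ we have $l:=n-k_0-k\ge n/2$. On $B(x',3r)$
we have $\|Df^l\|\le3e^{\beta n}$, and therefore
$L\circ f^l\ge\frac13e^{\chi n/2-\beta n}$ almost everywhere. This ball has
measure at least $e^{-5C'\beta n}$. For small $\beta$, that contradicts the
exponential tails.

\smallskip
\emph{Condition} (c). Let $\nu$ be an ergodic measure on $U$. Along a
$\nu$-typical orbit, the maximum in (a) is at most
$e^{(\max\{\lambda_1,0\}+o(1))n}$, where $\lambda_1$ is the top exponent. So
$\lambda_1>0$ by (a). The other exponent is negative because $|\det Df|\le1$.

For $\nu$-typical $x$, a sufficiently remote preimage of any unstable path from
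$x$ lies in a local unstable manifold. Thus a non-constant unstable path from $x$
traces an arc $J\subset W^u(x)$ with endpoint $x$. We claim that some iterate of
$J$ contains, or comes arbitrarily $C^1$-close to, any prescribed compact part of
some unstable separatrix. This is clear if $x$ is periodic.

If $\nu$ is not periodic, each local stable manifold has zero $\nu$-measure.
Restrict $\nu$ to a small piece of a Pesin block, and project it to a transversal
along the local stable manifolds. The projection has no atoms, so almost every
point is accumulated from both sides by its support. Hence, for typical $x$, the
interior of $J$ crosses transversally the local stable manifold of a point in the
support of the restricted measure. By Katok's theorem \cite{Ka}, that manifold is
a $C^1$ limit of local stable manifolds of periodic saddles. So $J$ crosses the
stable manifold of a saddle in $U$ transversally, and the claim follows from the
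inclination lemma.

By the hypothesis on separatrices, some iterate of $J$ therefore crosses $W^s(y)$
transversally, for a $\mu$-typical $y$. The forward orbit of $y$ returns to $\Pi$
arbitrarily close to $y_*$. By the inclination lemma in Pesin charts, the
corresponding iterates of $J$ contain arcs converging to $\gamma$. This proves
(c).

\smallskip
Theorem~\ref{t.A} and Lemma~\ref{l.rate} now give Corollary~\ref{c.B}. \qed

\subsection{Interval maps}

We use two known facts about the maps in Corollary~\ref{c.C}. By \cite{RL},
exponential mixing is equivalent to \emph{exponential shrinking of components}:
there are $\delta_0,\chi>0$ such that an interval $J\subset I$ with
$|f^n(J)|\le\delta_0$ has $|J|\le e^{-\chi n}$, for all $n\ge1$. For such maps,
Rivera-Letelier and Shen \cite{RLS} construct an induced Markov map $f^R$, defined
almost everywhere on a finite union of intervals. The branches of its iterates
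are diffeomorphisms onto these intervals, with uniformly bounded distortion, and
$\Leb\{R>n\}$ decays exponentially. The measure $\mu$ is obtained by spreading an
invariant probability of $f^R$ with bounded density.

\begin{proof}[Proof of Corollary~\ref{c.C}]
Suppose that (a) fails. Lemma~\ref{l.slow} gives an interval $J\subset I$ of
length $e^{-4\beta n}$ containing $f^kx$, with $|f^{n-k}(J)|\le3e^{-3\beta n}$.
For $4\beta<\chi$ and large $n$, this contradicts exponential shrinking. So (a)
holds.

By the Borel--Cantelli lemma, for almost every $y$ in the domain of $f^R$ the
gaps between consecutive return times, up to the first return after time $j$, are
$O(\log(j+2))$. If $i'<j'$ are two return times, then bounded distortion and
exponential shrinking give
\[
|Df^{j'-i'}(f^{i'}y)|\ge c\,e^{\chi(j'-i')}
\]
for a constant $c>0$. Given $i\le j$, take the nearest return times $i'\le i$ and
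$j'\ge j$. Then
\[
|Df^{j-i}(f^iy)|\ge c\,e^{\chi(j'-i')}e^{-\Lambda(i-i')-\Lambda(j'-j)}
\ge C^{-1}(j+1)^{-C}e^{\chi(j-i)},
\]
where $C$ depends on $y$. Choose a compact set $\Gamma$ of positive length on
which this bound and that of Lemma~\ref{l.rate} are uniform. Then (b) holds, with
$\gamma=I$ and $E^s_k=\{0\}$.

Finally, a non-constant unstable path lies in $I$, and its image is a
non-degenerate interval. By topological exactness one of its iterates has image
$I$, which gives (c). Theorem~\ref{t.A} completes the proof.
\end{proof}

\end{document}
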